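\documentclass[a4paper,12pt]{article}
\usepackage[text={6.5in,8.5in},centering]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\osc}{osc}

\title{Stochastic heat equation with spatially colored noise:\\ the fluctuation exponent is at least $c/d$}
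\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the linear stochastic heat equation on $\R^d$ with a Gaussian noise that is white in time and has a H\"older continuous spatial correlation. Whenever the quenched Lyapunov exponent $\gamma$ is negative, we prove that $\log u(t,x)$ fluctuates on a scale of at least $t^{c/d}$, where $c>0$ is an absolute constant. This is the order in $d$ predicted for the Kardar--Parisi--Zhang growth exponent by Wolf and Kert\'esz and by Kim and Kosterlitz. The result follows from a quantitative form of intermittency: the moment Lyapunov exponents satisfy $m_p-p\gamma\ge p^{Cd}$ for small $p$. We also show that these exponents determine the variance of $\log u(t,x)$ up to factors depending only on $d$.
\end{abstract}

\section{Introduction}

The subject of this paper is the stochastic heat equation
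\begin{equation}\label{E:SHE}
\Big(\frac{\partial}{\partial t}-\frac12\Delta\Big)u(t,x)=\lambda\,u(t,x)\,\dot M(t,x),\qquad t>0,\ x\in\R^d,
\end{equation}
in the It\^o sense, with $d\ge1$ and $\lambda>0$. The initial measure is either Lebesgue measure or $\delta_0$. The noise is centered and Gaussian, with $\E[\dot M(t,x)\dot M(s,y)]=\delta_0(t-s)f(x-y)$. We assume that $f$ is symmetric and nonnegative definite, that $0<f(0)<\infty$, and that
\begin{equation}\label{E:Holder}
\sup_{x\ne0}|x|^{-\kappa}\big(f(0)-f(x)\big)<\infty\quad\text{for some }\kappa\in(0,2].
\end{equation}
No sign or decay condition is imposed. The case of most interest is a smooth $f$ with compact support, when $\log u$ solves the Kardar--Parisi--Zhang (KPZ) equation \cite{KPZ} with short-range noise.

To state the results we need the Lyapunov exponents. Let $U(t)$ be the value at $(t,0)$ of the solution started from Lebesgue measure. For $p\in[0,1]$ set
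\[
m_p:=\lim_{t\to\infty}\frac1t\log\E[U(t)^p],\qquad
\gamma:=\lim_{t\to\infty}\frac1t\E\log U(t),\qquad
F(p):=m_p-p\gamma .
\]
Then $F\ge0$ and $F(1)=-\gamma$. We speak of \emph{strong disorder} when $\gamma<0$; this is often called very strong disorder. It holds for all large $\lambda$ (Example \ref{Eg:Large}). In that case, for $t>1/|\gamma|$, there is a unique $p(t)\in(0,1)$ such that
\[
t\,F(p(t))=1 .
\]

Chen and Kim \cite{CK} studied the phase transition of \eqref{E:SHE}, and of its nonlinear version, through the second moment. For typical realizations the relevant transition is the one between $\gamma=0$ and $\gamma<0$. See \cite{RT,Lacoin,COTX} for the present model and \cite{JL} for the state of the lattice theory. The main question about the phase $\gamma<0$ is the size of the fluctuations. One expects $\Var\log u(t,x)\approx t^{2\beta_d}$, with an exponent $\beta_d$ common to all short-range noises. The values
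\begin{equation}\label{E:Conj}
\beta_d=\frac1{2d+1},\qquad \beta_d=\frac1{d+2},\qquad \beta_d=\frac7{8d+13}
\end{equation}
were proposed in \cite{WK}, \cite{KK} and \cite{Oliveira}, respectively. They differ, but all have order $1/d$. A competing prediction \cite{LK,CM} is that $\beta_d=0$ above a critical dimension at most equal to four.

For $d=1$ and space-time white noise, the exponent $1/3$ was established in \cite{BQS}. For general lattice polymers with $d=1$, logarithmic lower bounds are proved in \cite{Piza,BC}. Lacoin \cite{Lacoin} obtained polynomial lower bounds for slowly decaying correlations. The classical inequality $2\beta_d\ge1-d\xi_d$ of Wehr and Aizenman \cite{WA}, where $\xi_d\ge1/2$ is the wandering exponent, says nothing when $d\ge2$.

We prove a lower bound of the order \eqref{E:Conj}, throughout the strong disorder phase. The first theorem concerns moments. In the whole paper, $c$ and $C$ are \emph{absolute} positive constants, which may change from line to line. Constants $C_*$, and the thresholds implicit in ``large $t$'' and ``small $p$'', may depend on $d$, $f$ and $\lambda$.

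\begin{theorem}\label{T:Mom}
If $\gamma<0$, then for all small $p>0$,
\[
F(2p)\le 2^{Cd}F(p)\qquad\text{and}\qquad m_p-p\gamma\ge p^{Cd}.
\]
In particular, $p(t)\le t^{-c/d}$ for all large $t$.
\end{theorem}

The second theorem identifies $1/p(t)$ as the scale of the fluctuations. It is a rigorous form of the replica scaling argument of Zhang \cite{Zhang}.

\begin{theorem}\label{T:Fluct}
For either initial measure, the following statements hold for all large $t$ and all $x\in\R^d$.

\noindent(1) If $\gamma=0$, then $\Var\log u(t,x)\le C_*\log t$.

\noindent(2) If $\gamma<0$, then
\begin{equation}\label{E:Var}
\frac{c}{d^2\,p(t)^2}\le\Var\log u(t,x)\le\frac{Cd^2}{p(t)^2},
\end{equation}
and consequently
\begin{equation}\label{E:Main}
\liminf_{t\to\infty}\frac{\log\Var\log u(t,x)}{2\log t}\ge\frac cd .
\end{equation}
Moreover, $\sup_{y\in\R}\PP(|\log u(t,x)-y|\le w_t)\to0$ whenever $w_t\,p(t)\to0$.
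\end{theorem}

\begin{remark}
The bound \eqref{E:Main} depends on neither $f$ nor $\lambda$, so it does not deteriorate near the phase transition. It excludes a finite upper critical dimension. We do not prove a matching upper bound $C/d$ for short-range noise, nor that the limit in \eqref{E:Main} exists. Our constant $c$ is far too small to separate the formulas in \eqref{E:Conj}.
\end{remark}

Here is the idea of the proof. Suppose that $p(t)$ stays close to a number $q$ over $m$ consecutive scales. Up to a contribution from earlier scales, the free energy along the polymer path is then confined to a strip of width about $dm/q$. A function in such a strip looks, at all but a fraction $e^{-cm}$ of times, as if it had no upward step of size $\sigma\gg d/q$. On the other hand, a Pr\'ekopa--Leindler inequality lets us insert such a step at any prescribed time, at a cost $e^{-Cq\sigma}$. The two facts are compatible only if $m\le Cd$.

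Several tools come from earlier work. The convexity in Lemma \ref{L:Basic} is due to W.-K. Chen \cite{WKChen}. Coarse-graining of fractional moments goes back to Comets and Vargas \cite{CV}. The telescoping of maxima in Lemma \ref{L:Score} is the idea of Dekking and Host \cite{DH}. Shear invariance is a standard property of \eqref{E:SHE}. For spin glasses, Aronow and Lopatto \cite{AL} pin one configuration and use Pr\'ekopa's theorem to pass from fractional moments to the variance. Lemmas \ref{L:PL} and \ref{L:Tail} apply the same principle to the polymer, and we claim no novelty for that principle.

Section \ref{S:Frac} compares finite-time moments with $F$. Theorems \ref{T:Mom} and \ref{T:Fluct} are proved in Sections \ref{S:Mom} and \ref{S:Fluct}. The appendices contain examples and the proofs of the two log-concavity lemmas.

\section{Fractional moments}\label{S:Frac}

\subsection{Some prerequisites}

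Let $G(t,x)=(2\pi t)^{-d/2}e^{-|x|^2/2t}$ and $v=\lambda^2f(0)$. For a continuous path $b$ on $[s,t]$, the variable $H(b)=\lambda\int_s^tM(\ud r,b_r)$ is centered Gaussian with variance $v(t-s)$. The fundamental solution of \eqref{E:SHE} is
\begin{equation}\label{E:FK}
Z(s,x;t,y)=G(t-s,y-x)\,\bE\exp\big(H(b)-v(t-s)/2\big),
\end{equation}
where $\bE$ averages over a Brownian bridge from $(s,x)$ to $(t,y)$. It satisfies the Chapman--Kolmogorov identity (see \cite{COTX}). Define
\[
L(s,x;t,y):=\log Z(s,x;t,y)-\gamma(t-s),\qquad
K(s,x;t,y):=L(s,x;t,y)+\frac{|x-y|^2}{2(t-s)} .
\]
The law of the noise is invariant under time shifts, time reversal and deterministic time-dependent translations of space. Hence $K(s,\cdot\,;t,\cdot)$ is a stationary field on $\R^{2d}$, and $U(t)$ has the law of $\int Z(0,0;t,y)\,\ud y$. Fields over nonoverlapping time intervals are independent. We write
\[
L_t:=L(0,0;t,0),\qquad a(t):=-\E L_t,\qquad g_t(p):=\log\E e^{pL_t}.
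\]
By \eqref{E:FK} and Jensen's inequality, $g_t(p)\le C_*(1+p^2)t$ for all $p\in\R$ and $t\ge1$, and $a(t)\le C_*t$.

\begin{lemma}\label{L:Basic}
Let $t\ge1$, and let $X$ be either $L_t$ or $\log U(t)-\gamma t$.

\noindent(1) We have $-a(t)\le\E X\le0$ and $g_t(p)\le\log\E e^{pX}\le tF(p)$ for $p\in[0,1]$.

\noindent(2) The function $\psi(p)=p^{-1}\log\E e^{pX}$, with $\psi(0)=\E X$, is convex.

\noindent(3) $F$ is continuous on $[0,1]$, and $F(p)/p^2$ is nondecreasing and at most $v/2$.
\end{lemma}

\begin{proof}
The Chapman--Kolmogorov identity and the concavity of $z^p$ and $\log z$ show that $\log\E[U(t)^p]$ and $\E\log U(t)$ are superadditive. So the limits $m_p$ and $\gamma$ exist, and the two quantities are at most $tm_p$ and $t\gamma$. Next, $\int Z(0,0;t,y)\,\ud y$ is an average, with weight $G(t,y)$, of variables distributed as $Z(0,0;t,0)/G(t,0)$. Since $G(t,0)\le1$, Jensen's inequality gives (1).

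By \cite[Theorem 1]{WKChen}, $p\mapsto p^{-1}\log\E e^{p\phi(g)}$ is convex whenever $g$ is a finite-dimensional standard Gaussian vector and $\phi$ is convex with all exponential moments finite. Expand the noise in independent standard Gaussian variables. The conditional expectation of $X$ given the first $N$ of them is a convex, $\sqrt{vt}$-Lipschitz function of these. Letting $N\to\infty$ gives (2).

Gaussian concentration also gives $F(p)\le vp^2/2$. By (2), $F(p)/p$ is convex, and it vanishes at $0$. Thus $F(p)/p^2$ is nondecreasing. Finally, the functions $t^{-1}\log\E[U(t)^p]$ are convex and uniformly bounded on $[-1,2]$, hence uniformly Lipschitz on $[0,1]$.
\end{proof}

In particular, $p(t)$ is decreasing, $p(t)\ge2/t$ for large $t$, and
\begin{equation}\label{E:sqrt}
p(t/\Gamma)\le\sqrt\Gamma\,p(t)\qquad(1\le\Gamma<t|\gamma|).
\end{equation}

\begin{lemma}\label{L:Reg}
Let $T$ be large and $1\le t\le3T$. For $z=(x,y)$ write $L(z)=L(0,x;t,y)$, and similarly for $K$. These fields have continuous versions, and
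\begin{equation}\label{E:supK}
\E\sup_{z\in[0,1]^{2d}}e^{2K(z)}\le e^{C_*T}.
\end{equation}
With probability at least $1-e^{-T^2}$,
\begin{equation}\label{E:Regular}
|L(z)-L(z')|\le1\quad\text{for all }z,z'\in[-2T^2,2T^2]^{2d}\text{ with }|z-z'|\le T^{-C_*}.
\end{equation}
\end{lemma}

\begin{proof}
Let $b$ be a bridge from $0$ to $0$, and let $l_z$ be the straight path with endpoints $z$. For $0<|z-z'|\le1$ put $H=H(b+l_z)$, $D=H(b+l_{z'})-H$ and $\theta=|z-z'|^{-\kappa/2}\ge1$. By Jensen's inequality,
\[
e^{\theta(K(z')-K(z))}=\Big(\frac{\bE e^{H+D}}{\bE e^H}\Big)^\theta\le\bE e^{H+\theta D}\;\bE e^{-H}.
\]
Given $b$, the variance of $\theta D$ is at most $C_*T$, by \eqref{E:Holder}. Therefore
\[
\E\exp\big(|K(z)-K(z')|/|z-z'|^{\kappa/2}\big)\le e^{C_*T}.
\]
For a fixed $k>4d/\kappa$ this implies $\E|e^{K(z)}-e^{K(z')}|^k\le e^{C_*T}|z-z'|^{k\kappa/2}$. Kolmogorov's criterion then gives \eqref{E:supK}.

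By Markov's inequality and a union bound, the following holds outside an event of probability $e^{-T^2}$. For every $j\ge0$, neighboring points of $2^{-j}\mathbb Z^{2d}\cap[-3T^2,3T^2]^{2d}$ satisfy $|K(z)-K(z')|\le2^{-j\kappa/2}(T^3+2dj)$. Dyadic chaining gives $|K(z)-K(z')|\le C_*T^3|z-z'|^{\kappa/4}$ for $|z-z'|\le1$. This proves continuity. It also proves \eqref{E:Regular}, since $K-L$ is $C_*T^2$-Lipschitz on the box.
\end{proof}

Call a time interval \emph{regular} if \eqref{E:Regular} holds for it. Fix once and for all
\[
\ell=\ell(T):=C_*\log T,
\]
with the constant so large that $(2T^2)^de^{-\ell}\le T^{-3}$ and the following holds. If $[s,t]$ and $[t,t']$ are regular and $x,y,z\in[-T^2,T^2]^d$, then
\begin{equation}\label{E:Glue}
L(s,x;t',z)\ge L(s,x;t,y)+L(t,y;t',z)-\ell .
\end{equation}
To obtain \eqref{E:Glue}, restrict the Chapman--Kolmogorov integral to a ball of radius $T^{-C_*}$ around $y$.

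\subsection{Statement of the result}

The next theorem compares time $t$ with a smaller time $r$. Its point is that the dimension multiplies $\log(T/r)$, whereas the full $\log T$ comes with a factor $p$.

\begin{theorem}\label{T:Box}
Let $T$ be large, $r\ge1$, $4r\le t\le T$ and $1/T\le p\le1$. Put
\[
R(p):=2p\,a(r)+Cd\log(T/r)+3p\,\ell(T).
\]
Then
\begin{align}
\log\E\exp\Big(p\sup_{x\in\R^d}L(0,0;t,x)\Big)&\le 2tF(p)+R(p),\label{E:Upper}\\
g_t(p)&\ge\tfrac12\,tF(p)-R(p).\label{E:Lower}
\end{align}
If moreover $p\ge2/T$ and $TF(p)\le1$, then
\begin{equation}\label{E:Mean}
p\,a(t)\le4p\,a(r)+Cd\log(T/r)+6p\,\ell(T).
\end{equation}
\end{theorem}

\subsection{Proof of Theorem \ref{T:Box}}

Tile $\R^d$ by closed cubes of side $\sqrt{r/p}\le T$, one of which, $Q$, is centered at the origin.

\begin{lemma}\label{L:Box}
For $r\le t\le T$ and every cube $Q'$ of the tiling,
\[
\log\E\sup_{Q\times Q'}e^{pK(0,\cdot\,;t,\cdot)}\le g_{t+2r}(p)+2p\,a(r)+2d+2p\ell .
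\]
\end{lemma}

\begin{proof}
By stationarity we may take $Q'=Q$ and use the time interval $[r,t+r]$. Let $K^*$ be the maximum of $K$ over $Q\times Q$, attained at $(x^*,y^*)$. Set
\[
\Lambda:=L(0,0;r,x^*)+L(r,x^*;t+r,y^*)+L(t+r,y^*;t+2r,0).
\]
The three quadratic terms add up to at most $d/p$. So the conditional mean of $\Lambda$, given the noise on $[r,t+r]$, is at least $K^*-2a(r)-d/p$. By Jensen's inequality,
\[
\E e^{pK^*}\le e^{2pa(r)+d}\,\E e^{p\Lambda}.
\]
By \eqref{E:Glue}, $\Lambda\le L_{t+2r}+2\ell$ outside an event of probability $4e^{-T^2}$. By \eqref{E:supK}, $\E e^{2\Lambda}\le e^{C_*T}$, so that event contributes at most $e^{C_*T-T^2/2}$ to $\E e^{p\Lambda}$. Since $g_{t+2r}(p)\ge-C_*T$, we get $\E e^{p\Lambda}\le2\exp(g_{t+2r}(p)+2p\ell)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Box}]
For $r\le t\le T$ let $N_t:=\sum_{Q'}\E\sup_{Q\times Q'}e^{pL(0,\cdot\,;t,\cdot)}$. We have
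\[
\sum_{Q'}e^{-p\operatorname{dist}(Q,Q')^2/2t}=\Big(1+2\sum_{k\ge0}e^{-k^2r/2t}\Big)^d\le\big(C\sqrt{T/r}\,\big)^d .
\]
Lemma \ref{L:Box} therefore gives
\begin{equation}\label{E:Nt}
\log N_t\le g_{t+2r}(p)+R(p)-p\ell .
\end{equation}
Together with Lemma \ref{L:Basic}(1), this proves \eqref{E:Upper}.

Next, decompose $\int Z(0,0;kt,y)\,\ud y$ according to the cubes visited at times $t,2t,\dots,kt$. Bound each factor by $|Q|$ times its supremum, and use $(\sum z_i)^p\le\sum z_i^p$ and independence. This gives $e^{-p\gamma kt}\,\E[U(kt)^p]\le(|Q|^pN_t)^k$. Letting $k\to\infty$ yields $tF(p)\le p\ell+\log N_t$. Combine this with \eqref{E:Nt} and replace $t$ by $t-2r\ge t/2$ to obtain \eqref{E:Lower}.

Finally, Lemma \ref{L:Basic}(2) gives $\psi(0)\ge2\psi(p/2)-\psi(p)$ for $X=L_t$. That is,
\[
p\,a(t)\le g_t(p)-4g_t(p/2)\le1+4R(p/2),
\]
which is \eqref{E:Mean}.
\end{proof}

\section{Lyapunov exponents of small order: proof of Theorem \ref{T:Mom}}\label{S:Mom}

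Assume that $\gamma<0$. Let $m\ge1$ and $n=4^m$. A \emph{profile} is a vector $y=(y_0,\dots,y_n)$ with $y_0=0$, and $\osc y:=\max y-\min y$. For $0\le k<n$, let $\mathbf 1_k$ be the profile equal to $1$ at indices larger than $k$ and to $0$ elsewhere. We begin with a deterministic test that detects a step much smaller than the oscillation.

\begin{lemma}\label{L:Score}
For every $\sigma>0$ there are functions $\Sigma_k$, $0\le k<n$, on profiles with the following properties.

\noindent(1) $|\Sigma_k(y)-\Sigma_k(y')|\le m\osc(y-y')$.

\noindent(2) For every $y$, at most $ne^{-m/2048}$ indices $k$ satisfy $\Sigma_k(y)\ge m\sigma/32$.

\noindent(3) If $\osc y\le m\sigma/32$, at least $n/16$ indices $k$ satisfy $\Sigma_k(y+\sigma\mathbf 1_k)\ge m\sigma/16$.
\end{lemma}

\begin{proof}
Divide $\{0,\dots,n-1\}$ repeatedly into four equal consecutive blocks. For a block $I$ with quarters $I^1,\dots,I^4$, listed from left to right, put
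\[
D_y(I):=\max_{I^3}y-\max_{I^1}y .
\]
Let $I_0\supset\dots\supset I_m=\{k\}$ be the blocks containing $k$. Let $\epsilon_j=1$ if $k\in I_j^2$, let $\epsilon_j=-1$ if $k\in I_j^4$, and let $\epsilon_j=0$ otherwise. With $[z]:=\max(-\sigma,\min(z,\sigma))$, define
\[
\Sigma_k(y):=\sum_{j=0}^{m-1}\epsilon_j\,[D_y(I_j)].
\]
Property (1) is clear. When $k$ is uniformly distributed, the terms are martingale differences bounded by $\sigma$. Azuma's inequality gives (2).

Adding $\sigma\mathbf 1_k$ increases $D_y(I_j)$ by $\sigma$ when $\epsilon_j=1$ and leaves it unchanged when $\epsilon_j=-1$. Hence
\[
\Sigma_k(y+\sigma\mathbf 1_k)\ge\sigma\,\#\{j:\epsilon_j=1\}-\sum_j|D_y(I_j)| .
\]
Now $|D_y(I)|\le4\big(\max_Iy-\frac14\sum_i\max_{I^i}y\big)$, and these bounds telescope after averaging over $k$. So the average of $\Sigma_k(y+\sigma\mathbf 1_k)$ is at least $m\sigma/4-4\osc y\ge m\sigma/8$. Since $\Sigma_k\le m\sigma$, property (3) follows.
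\end{proof}

We apply this test to the free energy along the polymer. Let $s\ge1$, and let $T=ns$ be large. Given the noise, let $\langle\cdot\rangle$ denote the average over $(\pi_0,\dots,\pi_n)$, where $\pi_0=\pi_n=0$ and the other points have density
\[
Z(0,0;T,0)^{-1}\prod_{j=1}^nZ\big((j-1)s,\pi_{j-1};js,\pi_j\big).
\]
Define the random profile $Y$ by $Y_j:=L(0,0;js,\pi_j)$, so that $Y_n=L_T$. For $0<j<n$ put $Y'_j:=L(js,\pi_j;T,0)$. The density $\varrho_j$ of $\pi_j$ satisfies
\[
\log\varrho_j(\pi_j)=Y_j+Y_j'-Y_n .
\]
Let $\cG$ be the event that $|\log\varrho_j(\pi_j)|\le\ell$ for all $0<j<n$.

\begin{lemma}\label{L:Good}
There is an event $\Omega$, depending only on the noise, with $\PP(\Omega^c)\le e^{-T^2/2}$, on which all intervals $[is,js]$, $0\le i<j\le n$, are regular and $\langle1_{\cG^c}\rangle\le1/T$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the event that all these intervals are regular and that each $\varrho_j$ gives mass at most $T^{-3}$ to the complement of $[-T^2,T^2]^d$. By \eqref{E:FK} and Jensen's inequality, the expectation of that mass is at most $e^{C_*T}$ times the corresponding probability for a Brownian bridge. It is thus at most $e^{C_*T-T^3}$. With Lemma \ref{L:Reg}, this bounds $\PP(\Omega^c)$.

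On $\Omega$, \eqref{E:Glue} gives $\varrho_j\le e^\ell$ inside the box. The part of the box where $\varrho_j<e^{-\ell}$ has mass at most $T^{-3}$. Sum over $j$.
\end{proof}

Fix $p\in(0,1)$. For a profile $y$, define $\cD(y)\ge0$ by
\begin{equation}\label{E:D}
Y_n+\cD(y):=\max\Big\{Y_n,\ y_n,\ \max_{0<j<n}(y_j+Y'_j-\ell),\ \max_{0<j<n}(Y_j+y_n-y_j)\Big\}.
\end{equation}
For a compact set $\cC$ of profiles put
\[
\Phi(\cC):=\E\Big\langle\sup_{y\in\cC}e^{py_n-\cD(y)}\Big\rangle,\qquad\Phi(\emptyset):=0 .
\]
The next lemma says that $\Phi(\cC)$ is a log-concave substitute for $\E\langle e^{pL_T}1_{\{Y\in\cC\}}\rangle$. The sets need not be convex.

\begin{lemma}\label{L:PL}
(1) For compact $\cA,\cB$ and $\delta\in(0,1)$,
\[
\Phi\big((1-\delta)\cA+\delta\cB\big)\ge\Phi(\cA)^{1-\delta}\Phi(\cB)^\delta .
\]
(2) We always have $py_n-\cD(y)\le pL_T$. On $\cG$ we have $\cD(Y)=0$ and, with $\theta=\min(p,1-p)$,
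\[
py_n-\cD(y)\le pL_T-\theta\big(\osc(y-Y)-2\ell\big).
\]
\end{lemma}

\begin{proof}
Part (1) is proved in Appendix \ref{S:PL}. For (2), put $z=y-Y$ and $\cD=\cD(y)$. Then
\[
\cD=\max\Big\{0,\ z_n,\ \max_{0<j<n}\big(z_j+\log\varrho_j(\pi_j)-\ell\big),\ \max_{0<j<n}(z_n-z_j)\Big\}.
\]
Since $\cD\ge\max(0,z_n)$, we have $(1-2\theta)\cD\ge(p-\theta)z_n$. Equivalently,
\[
pz_n-\cD\le-\theta(2\cD-z_n)\le0 .
\]
On $\cG$ the formula gives $\cD(Y)=0$. It also gives $z_n-\cD\le z_j\le\cD+2\ell$ for all $j$, so that $\osc z\le2\cD-z_n+2\ell$.
\end{proof}

The main step is that $p(t)$ cannot be nearly constant over many scales.

\begin{proposition}\label{P:Key}
Let $r$ be large, $m\ge1$ an integer, $T=16^mr$ and $q=p(T)$. Suppose that $0<\eta\le2^{-23}(1-q)$ and $p(r)\le(1+\eta)q$. Then
\begin{equation}\label{E:Key}
m\le C\big(\sqrt B+\eta q\,\ell(T)+\log(1/\eta)\big),\qquad\text{where }B:=q\,a(r)+dm+q\,\ell(T).
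\end{equation}
The threshold for $r$ does not depend on $m$ or $\eta$.
\end{proposition}

\begin{proof}
Suppose that \eqref{E:Key} fails for a sufficiently large absolute constant. We use the notation above with
\[
s:=4^mr,\qquad p:=(1-\eta)q,\qquad\cZ:=\E e^{pL_T}.
\]
Put
\[
\Theta_j:=\sup_xL(0,0;js,x),\qquad\Theta'_j:=\sup_xL(js,x;T,0),\qquad\Theta:=\max_j\max(\Theta_j,\Theta_j'),
\]
with $\Theta_0=\Theta'_n=0$. On $\cG$, for all $0\le j\le n$,
\begin{equation}\label{E:Sandwich}
L_T-\Theta_j'-\ell\le Y_j\le\Theta_j .
\end{equation}
Apply Theorem \ref{T:Box} with exponent $q$, using time reversal and a union bound over $j$. Note also that $q\,\E(L_t)_+\le\E e^{qL_t}\le e$ for $1\le t\le T$. We obtain an absolute constant $C_1\ge10$ such that
\begin{equation}\label{E:Tails}
\PP(\Theta>w)\le e^{C_1B-qw}\quad(w>0),\qquad q\,\E(L_t)_-\le C_1B\quad(s\le t\le T).
\end{equation}
In particular $e^{-C_1B}\le\cZ\le e$. Define
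\[
W:=\frac{3C_1B}{\eta q},\qquad\sigma:=\frac{m}{2^{15}\eta q}.
\]
Then $\max(\sigma,\ell)\le W$. Since \eqref{E:Key} fails, we also have
\begin{equation}\label{E:sigma}
4W\le m\sigma/32\qquad\text{and}\qquad\sigma\ge256\,\ell .
\end{equation}

\medskip\noindent\emph{Step 1: the typical profile lies in a strip.}
By H\"older's inequality and \eqref{E:Tails},
\[
\E[e^{pL_T};\Theta>W]\le e\,\PP(\Theta>W)^\eta\le e^{1-2C_1B}\le\cZ/10 .
\]
Also $\E[e^{pL_T};L_T<-W]\le e^{-pW}\le\cZ/10$. Lemma \ref{L:Good}, the Cauchy--Schwarz inequality and the bound $\cZ\ge e^{-C_*T}$ give
\begin{equation}\label{E:Gc}
\E\langle e^{pL_T}1_{\cG^c}\rangle\le2\cZ/T .
\end{equation}
Outside these three events, \eqref{E:Sandwich} gives $\osc Y\le4W$. Let
\[
\cA_k:=\big\{y:\ \osc y\le4W,\ \ \Sigma_k(y+\sigma\mathbf 1_k)\ge m\sigma/16\big\}.
\]
By \eqref{E:sigma} and Lemma \ref{L:Score}(3), such a $Y$ lies in at least $n/16$ of these sets. Since $\cD(Y)=0$ on $\cG$,
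\begin{equation}\label{E:A}
\frac1n\sum_k\Phi(\cA_k)\ge\frac{\cZ}{32}.
\end{equation}

\medskip\noindent\emph{Step 2: the cost of a large gain in time $s$.}
We claim that there is $J\ge W/\eta$ with
\begin{equation}\label{E:J}
\PP(L_s\ge J)\ge e^{-(1+2\eta)qJ}.
\end{equation}
If not, we integrate the tail and use $p(r)\le(1+\eta)q$ to get $\E e^{p(r)L_s}\le e^{2qW/\eta}+2/\eta$. Thus $g_s(p(r))\le CB/\eta^2$. But $sF(p(r))=4^m$, so \eqref{E:Lower} gives $g_s(p(r))\ge4^m/2-CB$. These two bounds contradict the failure of \eqref{E:Key}.

Also $\PP(L_s\ge J)\le e^{sF(1)-J}$, and $1-(1+2\eta)q\ge(1-q)/2$ is bounded below for large $r$. Hence \eqref{E:J} forces $J\le C_*T$.

\medskip\noindent\emph{Step 3: a large step at a prescribed time.}
Fix $k$ and consider the three independent events
\begin{gather*}
\big\{L(0,0;ks,0)\ge-W,\ \ \Theta_j\le W\text{ for }j\le k\big\},\qquad
\big\{L(ks,0;(k+1)s,0)\ge J\big\},\\
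\big\{L((k+1)s,0;T,0)\ge-W,\ \ \Theta'_j\le W\text{ for }j>k\big\}.
\end{gather*}
Conditions on an interval of length zero are omitted. By \eqref{E:Tails}, the first and the last event each have probability at least $1/2$. Intersect the three events with $\Omega$ and with $\{\Theta\le(1+3\eta)J\}$. Since $\eta qJ\ge3C_1B$,
\[
\PP\big(\Theta>(1+3\eta)J\big)\le e^{-2C_1B}e^{-(1+2\eta)qJ}.
\]
Since $J\le C_*T$, the probability of $\Omega^c$ is negligible as well. So the intersection has probability at least $\frac18e^{-(1+2\eta)qJ}$.

On this intersection, \eqref{E:Glue} and $\ell\le W\le\eta J$ give $L_T\ge(1-4\eta)J$. If $\cG$ also holds, then \eqref{E:Sandwich} gives
\[
-8\eta J\le Y_j\le\eta J\quad(j\le k),\qquad(1-6\eta)J\le Y_j\le(1+3\eta)J\quad(j>k).
\]
Therefore the set $\cB_k:=\{y:\|y-J\mathbf 1_k\|_\infty\le8\eta J\}$ satisfies
\begin{equation}\label{E:B}
\Phi(\cB_k)\ge\tfrac1{16}\exp\big(p(1-4\eta)J-(1+2\eta)qJ\big)\ge\tfrac1{16}e^{-7\eta qJ}\ge\cZ\,e^{-8\eta qJ}.
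\end{equation}

\medskip\noindent\emph{Step 4: small steps are cheap.}
Let $\delta=\sigma/J\in(0,1)$ and $\cC_k=(1-\delta)\cA_k+\delta\cB_k$. By Lemma \ref{L:PL}, \eqref{E:B} and $\Phi(\cA_k)\le\cZ$, we have $\Phi(\cC_k)\ge e^{-8\eta q\sigma}\Phi(\cA_k)$. With \eqref{E:A}, this gives
\begin{equation}\label{E:Cheap}
\frac1n\sum_k\Phi(\cC_k)\ge\frac{\cZ}{32}\,e^{-m/4096}.
\end{equation}

\medskip\noindent\emph{Step 5: small steps are rare.}
Let $y=(1-\delta)y'+\delta y''$ with $y'\in\cA_k$ and $y''\in\cB_k$. Then
\[
\osc(y-y'-\sigma\mathbf 1_k)\le\delta(4W+16\eta J)\le20\eta\sigma\le\sigma/64 .
\]
By Lemma \ref{L:Score}(1), $\Sigma_k(y)\ge3m\sigma/64$. So if $\Sigma_k(Y)<m\sigma/32$, then $\osc(y-Y)\ge\sigma/64$ for every $y\in\cC_k$. On $\cG$, Lemma \ref{L:PL}(2) and \eqref{E:sigma} then give
\[
\sup_{y\in\cC_k}e^{py_n-\cD(y)}\le e^{pL_T-\theta\sigma/128}\le e^{pL_T-m}.
\]
The last inequality uses $\theta\ge q(1-q)/2$ and $\eta\le2^{-23}(1-q)$. For the remaining $k$, and off $\cG$, we bound the supremum by $e^{pL_T}$. Lemma \ref{L:Score}(2) and \eqref{E:Gc} yield
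\[
\frac1n\sum_k\Phi(\cC_k)\le\cZ\big(e^{-m/2048}+e^{-m}+2/T\big)\le4\cZ\,e^{-m/2048}.
\]
This contradicts \eqref{E:Cheap}, because $m$ exceeds a large absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Mom}]
Taking $r=1$ and $T=t$ in \eqref{E:Mean} gives the rough bound
\begin{equation}\label{E:Rough}
p(t)\,a(t)\le C_*\log t .
\end{equation}
We first show that $p(t)\to0$. Otherwise $p(r)/p(r^2)\to1$, and Proposition \ref{P:Key} applies with $r=16^m$, any fixed small $\eta$, and all large $m$. By \eqref{E:Rough} it gives $m\le C_*\sqrt m+C_*\eta m+C\log(1/\eta)$. This is false for small $\eta$ and large $m$. Hence $p(t)\to0$, and $F>0$ on $(0,1]$.

Now define
\[
t_k:=\frac1{F(16^{-k})},\qquad\tau_k:=\log\frac{t_{k+1}}{t_k},\qquad\alpha_k:=16^{-k}a(t_k),\qquad\varepsilon_k:=16^{-k}\ell(t_k).
\]
Thus $p(t_k)=16^{-k}$, and $t_{k+1}\ge256\,t_k$ by Lemma \ref{L:Basic}(3). For large $k$, \eqref{E:Mean} gives
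\begin{equation}\label{E:Rec1}
16^{-k-1}a(t)\le\tfrac14\alpha_k+Cd\,\tau_k+6\varepsilon_{k+1}\qquad(4t_k\le t\le t_{k+1}).
\end{equation}

Take $\eta=2^{-24}$ and an absolute integer $N$ with $(1+\eta)^N\ge16$. Let $m=\lfloor\tau_k/(N\log16)\rfloor$. If $m\ge1$, then $p(\cdot)$ varies by a factor at most $1+\eta$ on one of the intervals $[16^{im}t_k,16^{(i+1)m}t_k]$, $0\le i<N$. Proposition \ref{P:Key} applies to that interval, and \eqref{E:Rec1} shows that $B\le C(\alpha_k+d\tau_k+\varepsilon_{k+1})$ there. Whether or not $m\ge1$, we conclude that $\tau_k\le C(1+\sqrt{\alpha_k+d\tau_k}+\varepsilon_{k+1})$. Hence
\begin{equation}\label{E:Rec2}
\tau_k\le C\big(d+\sqrt{\alpha_k}+\varepsilon_{k+1}\big).
\end{equation}

By \eqref{E:Rough}, the right side of \eqref{E:Rec2} is $o(\log t_{k+1})$. So $\log t_{k+1}/\log t_k\to1$, which implies $\varepsilon_k\to0$. Inserting \eqref{E:Rec2} into \eqref{E:Rec1}, we get for large $k$
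\[
\alpha_{k+1}\le\tfrac14\alpha_k+Cd\sqrt{\alpha_k}+Cd^2\le\tfrac12\alpha_k+Cd^2 .
\]
Therefore $\alpha_k\le Cd^2$, and then $\tau_k\le Cd$, for all large $k$.

If $16^{-k-1}\le p\le16^{-k}$ with $k$ large, it follows that
\[
\frac{F(2p)}{F(p)}\le\frac{t_{k+1}}{t_{k-1}}\le2^{Cd},\qquad F(p)\ge\frac1{t_{k+1}}\ge e^{-Cdk}\ge p^{Cd}.
\]
The last inequality, applied at $p=p(t)$, gives $p(t)\le t^{-c/d}$.
\end{proof}

\section{Fluctuations: proof of Theorem \ref{T:Fluct}}\label{S:Fluct}

For either initial measure, $\log u(t,x)$ has, up to an additive constant, the law of one of the two variables $X$ in Lemma \ref{L:Basic}. We need one more lemma, which is proved in Appendix \ref{S:PL}.

\begin{lemma}\label{L:Tail}
The function $S(y):=\E\min(1,e^{X-y})$ is log-concave on $\R$.
\end{lemma}

Note that $S(y)=\PP(X+\mathsf e>y)$, where $\mathsf e$ is an independent exponential variable of mean one.

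\begin{proof}[Proof of Theorem \ref{T:Fluct}]
By Lemma \ref{L:Basic}, for $p\in(0,1]$,
\begin{equation}\label{E:VarUp}
\Var X=2\psi'(0)\le\frac{2(\psi(p)-\psi(0))}p\le\frac{2\big(tF(p)+p\,a(t)\big)}{p^2}.
\end{equation}
If $\gamma=0$, then $F(1)=0$, and \eqref{E:Mean} with $p=r=1$ gives $a(t)\le C_*\log t$. This proves (1).

Let $\gamma<0$. For $t\in[t_{k+1},t_{k+2}]$, apply \eqref{E:Mean} with $r=t_k$, $T=t$ and $p=p(t)$. The bounds on $\alpha_k$, $\tau_k$ and $\varepsilon_k$ from the previous proof give, for large $t$,
\begin{equation}\label{E:Sharp}
p(t)\,a(t)\le Cd^2 .
\end{equation}
Together with \eqref{E:VarUp}, this is the upper bound in \eqref{E:Var}.

For the lower bound, fix $\Gamma\ge C_2d^2$, where $C_2$ is a large absolute constant. Let $r=t/\Gamma$ and $p=p(r)$, so that $tF(p)=\Gamma$ and $p\,\ell(t)\to0$. By \eqref{E:Lower} and \eqref{E:Sharp}, for large $t$,
\begin{equation}\label{E:MomLow}
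\log\E e^{pX}\ge\Gamma/2-C(d^2+d\log\Gamma)\ge3\Gamma/8+1 .
\end{equation}
Put $y_*=3\Gamma/(8p)$. Suppose that the right derivative of the convex function $-\log S$ at $y_*$ exceeds $2p$. Then $S(y)\le e^{-2p(y-y_*)}$ for $y\ge y_*$, and
\[
\E e^{pX}\le p\int_\R e^{py}S(y)\,\ud y\le2e^{py_*}.
\]
This contradicts \eqref{E:MomLow}. By convexity, the density $-S'$ of $X+\mathsf e$ is therefore at most $2p$ on $(-\infty,y_*)$. Moreover, $F(p/4)\le F(p)/16$ gives
\[
S(y_*)\le\exp\big(-py_*/4+tF(p/4)\big)\le e^{-\Gamma/32}.
\]
Using \eqref{E:sqrt}, we conclude that for all $y\in\R$ and $w>0$,
\begin{equation}\label{E:Anti}
\PP(|X+\mathsf e-y|\le w)\le4\sqrt\Gamma\,p(t)\,w+e^{-\Gamma/32}.
\end{equation}

Take $\Gamma=C_2d^2$ and $w=1/(16\sqrt\Gamma\,p(t))$. Then the right side is at most $1/2$, so $\Var X+1\ge w^2/2$. This proves the lower bound in \eqref{E:Var}, and \eqref{E:Main} follows from Theorem \ref{T:Mom}.

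Finally, $\PP(|X-y|\le w_t)\le2\,\PP(|X+\mathsf e-y|\le w_t+1)$. Apply \eqref{E:Anti}, let $t\to\infty$, and then let $\Gamma\to\infty$.
\end{proof}

\appendix
\section{Appendix: Examples}

\begin{example}(Admissible kernels)
Condition \eqref{E:Holder} holds for every $C^2$ correlation function. This includes white noise convolved in space with a smooth compactly supported function. It also holds for the Ornstein--Uhlenbeck, Poisson and Cauchy kernels considered in \cite{CK}.
\end{example}

\begin{example}(Large coupling)\label{Eg:Large}
For every admissible $f$, we have $\gamma<0$ when $\lambda$ is large. Let $b$ be a Brownian motion, $h=A/\lambda^2$ and $t=Nh$. On $[jh,(j+1)h)$, let $\bar b$ equal the point of $\sqrt h\,\mathbb Z^d$ nearest to $b_{jh}$. By the Cauchy--Schwarz inequality,
\[
\E\log U(t)\le\tfrac12\E\log\bE e^{2H(\bar b)}+\tfrac12\log\E\,\bE e^{2(H(b)-H(\bar b))}-\tfrac12vt .
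\]
The probabilities of the possible values of $\bar b$ satisfy $\sum\mathbf P(\bar b)^{1/8}\le e^{C_dN}$, with $C_d$ depending only on $d$. Taking the moment of order $1/8$ bounds the first term by $4C_dN+vt/8$. This equals $vt/4$ when $A=32C_d/f(0)$. By \eqref{E:Holder} and the independence of Brownian increments, the second term is $o(1)N$ as $\lambda\to\infty$. Hence $\gamma\le-(1/4-o(1))v$.
\end{example}

\section{Log-concavity: proofs of Lemmas \ref{L:PL}(1) and \ref{L:Tail}}\label{S:PL}

We use the Pr\'ekopa--Leindler inequality \cite{Prekopa} in the following form. Let $\nu$ be a measure with a log-concave density on a finite-dimensional vector space. Suppose that nonnegative measurable functions satisfy $\phi((1-\delta)z+\delta z')\ge\phi_0(z)^{1-\delta}\phi_1(z')^\delta$ for all $z,z'$. Then
\[
\int\phi\,\ud\nu\ge\Big(\int\phi_0\,\ud\nu\Big)^{1-\delta}\Big(\int\phi_1\,\ud\nu\Big)^\delta .
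\]

\medskip\noindent\emph{Reduction to finite dimensions.}
Write the noise in spectral form, $M(t,x)=\int e^{i\xi\cdot x}\widehat M(t,\ud\xi)$. Choose odd measurable maps $\xi\mapsto\xi_N$ with finite range that converge pointwise to the identity. Define $M_N$ by replacing $e^{i\xi\cdot x}$ with $e^{i\xi_N\cdot x}$. For $h=s/N$, the fields
\[
\omega_j:=\lambda\big(M_N(jh,\cdot)-M_N((j-1)h,\cdot)\big)
\]
are independent, stationary and Gaussian. They lie in a finite-dimensional space of trigonometric polynomials.

In \eqref{E:FK} replace $H(b)$ by $\sum_j\omega_j(b_{jh})$, keeping $\gamma$ and $\ell$ fixed. For each continuous $b$, this sum has the same variance as $H(b)$ and converges to it in $L^2$. So each partition function converges in $L^1$.

The quantity $\Phi(\cC)$ is the integral over $(\pi_j)$ of the expectation of a continuous function of finitely many partition functions. By Lemma \ref{L:PL}(2), this function is at most $e^{pL_T}$ times the density of $(\pi_j)$. By Jensen's inequality, its $L^2$ norm is bounded by a multiple of $\prod_jG(s,\pi_j-\pi_{j-1})$, uniformly in $N$. Hence $\Phi(\cC)$ converges as $N\to\infty$. So does $S(y)$, with $h=t/N$. It suffices to treat the discretized model.

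\medskip\noindent\emph{The noise seen from the path.}
For a discrete path $x=(x_j)$ and a time interval $I$ made of whole steps, put
\[
\cE_I(x):=\sum_{j\in I}\Big(\omega_j(x_j)-\frac{|\nabla x_j|^2}{2h}-c_h\Big),\qquad
\nabla x_j:=x_j-x_{j-1},
\]
where $c_h=\frac d2\log(2\pi h)+(v/2+\gamma)h$. Let $L_I(x)$ be the value of $L$ between the endpoints of $x$ on $I$, and let $V_I:=L_I-\cE_I$. In terms of $\tilde\omega_j:=\omega_j(x_j+\cdot)$,
\begin{align*}
\cE_I&=\sum_{j\in I}\Big(\tilde\omega_j(0)-\frac{|\nabla x_j|^2}{2h}-c_h\Big),\\
V_I&=\log\int\exp\sum_{j\in I}\Big(\tilde\omega_j(\zeta_j)-\tilde\omega_j(0)-\frac{\nabla x_j\cdot\nabla\zeta_j}h-\frac{|\nabla\zeta_j|^2}{2h}\Big)\ud\zeta,
\end{align*}
where $\zeta$ vanishes at both ends of $I$. Thus $\cE_I$ is concave and $V_I$ is convex, jointly in $(x,\tilde\omega)$. For each fixed $x$, the field $\tilde\omega$ has the law of $\omega$. So $\E\int\ud x$ is integration in $(x,\tilde\omega)$ against the product $\nu$ of Lebesgue measure and a Gaussian measure.

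\begin{proof}[Proof of Lemma \ref{L:PL}(1)]
The path has density $\exp(\cE_{[0,T]}-Y_n)$ under $\langle\cdot\rangle$. By \eqref{E:D},
\[
\Phi(\cC)=\int\sup_{y\in\cC}e^{py_n-\Psi(x,\tilde\omega,y)}\,\ud\nu,
\]
where $\Psi$ is the maximum of the functions
\[
V_{[0,T]},\qquad y_n-\cE_{[0,T]},\qquad y_j-\cE_{[0,js]}+V_{[js,T]}-\ell,\qquad V_{[0,js]}+y_n-y_j-\cE_{[js,T]},
\]
over $0<j<n$. Each of these is jointly convex in $(x,\tilde\omega,y)$, and so is $\Psi$. The integrands for $\cA$, $\cB$ and $(1-\delta)\cA+\delta\cB$ therefore satisfy the hypothesis of the Pr\'ekopa--Leindler inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:Tail}]
Write $e^X=\int e^{\cE(x)}\ud x$, with $\cE=\cE_{[0,t]}$. The last point of the path is fixed if $X=L_t$, and free in the other case. Then $V=X-\cE$ is given by the formula above, with the last point of $\zeta$ fixed or free accordingly. So $V$ is convex, and
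\[
S(y)=\E\int e^{\cE-\max(X,y)}\ud x=\int e^{-\max(V,\;y-\cE)}\,\ud\nu .
\]
The integrand is jointly log-concave in $(x,\tilde\omega,y)$, which proves the lemma.
\end{proof}

\end{document}
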